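\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[proposition]{Example}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\debar}{\bar{\partial}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Tr}{Tr}

\title{B\'ezout inequalities on compact complex manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a holomorphic mapping between compact complex manifolds, not assumed to be K\"ahler. We bound the total Betti number and the number of isolated points of the preimage of a fixed analytic set by the volume of the graph of $f$, up to a logarithmic factor. Consequently, for any holomorphic self-mapping of a compact complex manifold, the Betti numbers of periodic sets and of iterated intersections grow at a rate not exceeding the topological entropy. We also prove a Milnor--Thom bound on any compact complex manifold, and a B\'ezout inequality for isolated intersection points on any good one. An example shows that the last inequality fails for intersections of positive dimension.
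\end{abstract}

\maketitle

\section{Introduction}

Many applications of intersection theory rest on B\'ezout's inequality, which bounds the size of an intersection, proper or not, by the degrees of the factors. Samuelsson Kalm \cite{SK} has constructed a pullback of analytic cycles, and of more general currents, under any holomorphic mapping to a Hermitian manifold, and has suggested dynamics as a field of application. His construction needs no K\"ahler metric, but it comes without estimates. In this paper we prove estimates of B\'ezout type for pullbacks and intersections without any K\"ahler hypothesis.

If $Z$ is a compact complex space, possibly non-reduced, we let
$$
b(Z)=\sum_j\dim H^j(Z,\C),\qquad \ell(Z)=\sum_{x\ \text{isolated in}\ Z}\dim_\C\OO_{Z,x}.
$$
The volume of an analytic set $A$ of pure dimension $p$ in a Hermitian manifold $(W,\omega)$ is $\vol A=\int_A\omega^p$. Products are given the product metric. The graph of a mapping $f$ is denoted by $\Gamma_f$, and $\|df\|$ is the supremum norm of its differential.

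\begin{theorem}\label{thm1}
Let $X$ and $Y$ be compact complex Hermitian manifolds, $m=\dim X$, and let $B\subset X\times Y$ be a closed analytic subspace. There is a constant $C$ with the following property: If $f\colon X\to Y$ is any holomorphic mapping, $i(x)=(x,f(x))$, and $Z=i^{-1}(B)$, then
\begin{equation}\label{main}
b(Z)+\ell(Z)\leq C\,\vol(\Gamma_f)\,\big(\log(e+\|df\|)\big)^{2m+1}.
\end{equation}
\end{theorem}

Nothing is assumed about the dimension or the singularities of $Z$. Under iteration the logarithmic factor grows only polynomially. For a self-mapping $f$ of $X$, let
$$
h_a(f)=\limsup_{n\to\infty}\frac1n\log\vol(\Gamma_{f^n})
$$
be the algebraic entropy, i.e., the logarithm of the largest dynamical degree.

\begin{theorem}\label{thm2}
Let $f$ be a holomorphic self-mapping of a compact complex manifold $X$. Let $Z_n$ be either the space of fixed points of $f^n$, or the space $A\cap f^{-n}(A')$, where $A$ and $A'$ are fixed closed analytic subspaces of $X$. Then
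\begin{equation}\label{growth}
\limsup_{n\to\infty}\frac1n\log\big(b(Z_n)+\ell(Z_n)\big)\leq h_a(f)\leq h_{\mathrm{top}}(f).
\end{equation}
\end{theorem}

The bound is optimal, since equality holds throughout for the periodic points of a non-constant endomorphism of $\PP^m$.

Our next result covers meromorphic mappings and correspondences as well. Fix a finite family $\mathcal B$ of closed analytic subspaces of Cartesian powers of $X$. A \emph{$\mathcal B$-condition} on $(x_1,\ldots,x_n)\in X^n$ is an equation $(x_{j_1},\ldots,x_{j_r})\in B$ or an inequation $(x_{j_1},\ldots,x_{j_r})\notin B$, where $B\subset X^r$ belongs to $\mathcal B$.

\begin{theorem}\label{thm3}
For any compact complex manifold $X$ and any such family $\mathcal B$ there is a constant $C$ such that, if $Z\subset X^n$ is defined by $s$ $\mathcal B$-conditions, then
$$
\sum_j\dim H_c^j(Z,\C)\leq C^{n+s}.
$$
If all the conditions are equations, then also $\ell(Z)\leq C^{n+s}$.
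\end{theorem}

This is an analogue for compact complex manifolds of the bound of Milnor \cite{Mi} and Thom \cite{Th} for algebraic sets. It implies that the Betti numbers in Theorem~\ref{thm2} grow at most exponentially also for meromorphic $f$; see Example~\ref{mero}.

Following \cite{SK}, a manifold $Y$ is called \emph{good} if the ideal sheaf of the diagonal in $Y\times Y$ is generated by a holomorphic section of a vector bundle. Such manifolds need not be K\"ahler, see Remark~\ref{hopf}. On them we can count isolated intersection points of arbitrary analytic sets, with no logarithmic loss.

\begin{theorem}\label{thm4}
Let $Y$ be a good compact complex Hermitian manifold. There is a constant $C$ such that, for all pure-dimensional analytic sets $A_1,A_2\subset Y$ of complementary dimensions, the number of isolated points of $A_1\cap A_2$, counted with intersection multiplicities, is at most
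$$
C\,\vol(A_1)\vol(A_2).
$$
Moreover, if $f$ is a dominant meromorphic self-mapping of $Y$, then the number $P_n(f)$ of isolated points, counted with multiplicities, in the intersection of $\Gamma_{f^n}$ and the diagonal is at most $C\vol(\Gamma_{f^n})$. In particular, $\limsup n^{-1}\log P_n(f)\leq h_a(f)$.
\end{theorem}

The intersections here may have components of positive dimension as well. We do not know whether goodness can be dropped in Theorem~\ref{thm4}, or the logarithm in Theorem~\ref{thm1}. For a meromorphic mapping of a manifold that is not good we thus get an exponential bound, but not the rate $h_a(f)$.

\smallskip

The usual approach to such estimates is to bound the mass of the whole intersection current, excess components included. On a K\"ahler manifold this is possible because masses of positive closed currents are cohomological. Without a K\"ahler metric the required mass bound is false. In Example~\ref{counter} we give a compact complex manifold with a smooth hypersurface $D$ and surfaces $A_N$, intersecting $D$ properly, such that $\vol A_N=O(N)$ while $[D]\wedge[A_N]$ has mass at least $N(N-2)/9$. In particular, the Gysin mapping of \cite{SK} is unbounded in the mass norm already on Lelong currents.

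We therefore estimate cohomology of coherent sheaves instead of masses of currents. Both $b(Z)$ and $\ell(Z)$ are bounded by the cohomology of derived pullbacks of finitely many fixed sheaves. By means of superconnections, this cohomology is bounded by the number of small eigenvalues of a Dolbeault Laplacian, and this number is insensitive to how degenerate the intersection is. For Theorem~\ref{thm1} the Laplacian is that of $\Gamma_f$, whose curvature we cannot control, and the main step is to count its small eigenvalues in terms of the volume. For Theorem~\ref{thm3} it is the Laplacian of $X^n$, and the point is to get bounds that are only exponential in $n$. For Theorem~\ref{thm4} we thicken the intersection using pure resolutions and apply holomorphic Morse inequalities.

\smallskip

Let us compare with earlier work. Artin and Mazur \cite{AM} proved that isolated periodic points grow at most exponentially for a dense set of smooth mappings. Arnold \cite{Ar} proved exponential bounds for the topology of generic iterated intersections, and raised the question whether analyticity can replace genericity. The answer is negative for real analytic mappings, by Kozlovski \cite{Ko}; see also \cite{As} for periodic points. It is negative for intersection multiplicities of holomorphic germs too, by Gignac \cite{Gi}. Theorems~\ref{thm2} and \ref{thm3} give a positive answer on all compact complex manifolds.

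On compact K\"ahler manifolds, Dinh, Nguy\^en, and Truong \cite{DNT} proved that $h_a(f)$ bounds the growth rate of isolated periodic points of meromorphic mappings. They use the density currents of Dinh and Sibony \cite{DS}; see \cite[Theorem~2.1]{Bez} for a recent B\'ezout inequality on K\"ahler manifolds in the same framework. Vu \cite{Vu} extended density currents to non-K\"ahler manifolds under conditions of the type $dd^c\omega^j=0$, and obtained the bound of \cite{DNT} on all compact complex surfaces. Xia and Zhang \cite{XZ} have recently shown that Monge--Amp\`ere masses can be unbounded on a compact Hermitian manifold; Example~\ref{counter} exhibits a related phenomenon for cycles. The sources of the techniques we use are given where they appear.

Section~\ref{prelim} recalls what we need about superconnections, and in Section~\ref{betti} we bound Betti numbers by coherent cohomology. Theorems~\ref{thm1} and \ref{thm2} are proved in Section~\ref{graph}, Theorem~\ref{thm3} in Section~\ref{systems}, and Theorem~\ref{thm4} in Section~\ref{good}. Section~\ref{obstruction} contains the counterexample.

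\section{Preliminaries and superconnections}\label{prelim}

Let $M$ be a compact complex manifold. If $\K$ is a complex of sheaves of vector spaces on $M$ with bounded cohomology, we let
$$
h(M,\K)=\sum_j\dim\HH^j(M,\K).
$$
This number is invariant under shifts and quasi-isomorphisms, and it is subadditive in short exact sequences.

Assume that $M$ is Hermitian and let $G\to M$ be a Hermitian holomorphic vector bundle. We let $D_G=\debar+\debar^*$ on $\E^{0,\bullet}(M,G)$. The number of eigenvalues of $D_G^2$ in $[0,\lambda]$, counted with multiplicities, is denoted by $\N(D_G,\lambda)$. If $\mathcal H$ is a vector space of smooth forms on which $\|D_Gu\|^2\leq\lambda\|u\|^2$, then by the min-max principle
\begin{equation}\label{minmax}
\dim\mathcal H\leq\N(D_G,\lambda)\leq e^\lambda\Tr e^{-D_G^2}.
\end{equation}

A coherent sheaf on a compact complex manifold $W$ need not have a resolution by holomorphic vector bundles, but there is a substitute. A (flat antiholomorphic) \emph{superconnection} is a graded smooth vector bundle $E\to W$ of finite rank together with an operator $A$ on $\E^{0,\bullet}(W,E)$, of total degree $1$, such that $A^2=0$ and
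$$
A(\varphi\wedge u)=\debar\varphi\wedge u+(-1)^{\deg\varphi}\varphi\wedge Au.
$$
It defines a complex of fine sheaves of $\OO_W$-modules. We will use two facts. By a theorem of Block \cite{Bl}, every coherent sheaf on $W$ is isomorphic in the derived category to the complex defined by a superconnection. Moreover, pullback and graded tensor product of superconnections represent the derived pullback $Lg^*$ and the derived tensor product $\otimes^L$. See \cite[Chapters~5 and 6]{BSW} for both statements.

\begin{lemma}\label{dirac}
To each coherent sheaf $\F$ on a compact complex manifold $W$ one can associate a finite-dimensional graded Hermitian vector space $H$ and a form $\alpha\in\E^{0,\bullet}(W)\otimes\operatorname{End}H$, of odd total degree, such that the following holds. Let $g_e\colon M\to W_e$, $e=1,\ldots,s$, be holomorphic mappings, and let $\F_e$ be coherent sheaves on $W_e$ with associated data $(H_e,\alpha_e)$. Then, for any Hermitian metrics on $M$ and $G$,
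\begin{equation}\label{kernel}
h\big(M,G\otimes Lg_1^*\F_1\otimes^L\cdots\otimes^L Lg_s^*\F_s\big)\leq\dim\ker\big(D_G+V_1+\cdots+V_s\big).
\end{equation}
Here the operators act on the graded tensor product $\E^{0,\bullet}(M,G)\otimes H_1\otimes\cdots\otimes H_s$, and $V_e$ is the sum of multiplication by $g_e^*\alpha_e$ and its adjoint.
\end{lemma}

\begin{proof}
Represent $\F$ by a superconnection $(E,A)$ and embed $E$ as a graded smooth subbundle of a trivial Hermitian bundle $W\times H$. Extend $A$ to $\E^{0,\bullet}(W)\otimes H$ by letting it act on $E^\perp$-valued forms as $\debar$ followed by the orthogonal projection on $E^\perp$. The extension satisfies Leibniz' rule, so it equals $\debar+\alpha$ for some odd $\alpha$.

The operator $\debar+\sum_e g_e^*\alpha_e$ preserves the forms with values in $G\otimes g_1^*E_1\otimes\cdots\otimes g_s^*E_s$ and also their orthogonal complement. Hence, so does its adjoint. On the first of these summands the operator is a superconnection representing the complex in \eqref{kernel}, and so it is the differential of an elliptic complex that computes the hypercohomology. By Hodge theory, this hypercohomology is isomorphic to the kernel of $D_G+\sum_eV_e$ on that summand.
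\end{proof}

\section{Betti numbers and derived pullbacks}\label{betti}

If $B\subset W$ is a closed analytic subspace with ideal sheaf $\J$, we let $\Omega_B^\bullet=\Omega_W^\bullet/(\J,d\J)$. The $\Omega_B^q$ are coherent sheaves on $W$. By the theorem of Bloom and Herrera \cite{BH}, for any compact complex space $Z$ the natural mapping
\begin{equation}\label{bloom}
H^*(Z,\C)\to\HH^*(Z,\Omega_Z^\bullet)
\end{equation}
is injective. (The non-reduced case follows from the reduced one by composing with $\Omega_Z^\bullet\to\Omega^\bullet_{Z_{red}}$.) We will factorize \eqref{bloom} through a truncated derived de~Rham complex. The idea that such complexes capture singular cohomology comes from Bhatt \cite{Bh}, but we give a direct argument.

\begin{proposition}\label{bettiprop}
Let $g\colon M\to W$ be a holomorphic mapping between compact complex manifolds, $B\subset W$ a closed analytic subspace, and $Z=g^{-1}(B)$. Then both $b(Z)$ and $\ell(Z)$ are at most
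\begin{equation}\label{sum}
\sum_{p+q+a\leq\dim M}h\big(M,\Omega_M^p\otimes g^*S^a\Omega_W^1\otimes Lg^*\Omega_B^q\big),
\end{equation}
where $p,q,a\geq0$ and $S^a$ denotes symmetric power.
\end{proposition}

\begin{proof}
The cohomology sheaves of $Lg^*\OO_B$ have support in $Z$, and the one in degree $0$ is $\OO_Z$. Each isolated point $x$ of $Z$ therefore contributes a direct summand $\OO_{Z,x}$ to $\HH^0(M,Lg^*\OO_B)$. Thus $\ell(Z)$ is bounded by the term with $p=q=a=0$.

To bound $b(Z)$, consider the sheaves of differential graded algebras
$$
\mathcal P=\Omega_M^\bullet,\qquad\Lambda=g^{-1}\Omega_W^\bullet,\qquad\mathcal Q=g^{-1}\Omega_B^\bullet
$$
on $M$. Both $\mathcal P$ and $\mathcal Q$ are $\Lambda$-algebras. Form the bar construction
$$
\mathcal T_k=\mathcal P\otimes_\C\Lambda^{\otimes k}\otimes_\C\mathcal Q,\qquad k\geq0.
$$
Its boundary operator $\delta$ is the alternating sum of the multiplications of adjacent factors. Let $\mathcal T_k^w$ be the part of total form degree $w$. Then $\delta$ preserves $w$, while the de~Rham differential $d$ raises $w$ by one. Let $\mathcal T$ be the total complex, with $\mathcal T_k^w$ in degree $w-k$ and differential $\delta+(-1)^kd$, modulo the subcomplex where $w>\dim M$.

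The section $1\otimes1$ of $\mathcal T_0^0$ is closed and vanishes outside $Z$, so it defines a morphism $\C_Z\to\mathcal T$. Restriction to $Z$ followed by exterior multiplication gives a mapping $\mathcal T_0\to\Omega_Z^\bullet$. It vanishes on $\delta\mathcal T_1$ and in form degrees $>\dim M$, so it defines a morphism $\mathcal T\to\Omega_Z^\bullet$. The composition of these morphisms induces \eqref{bloom}. Filtering $\mathcal T$ by $w$ we thus get
\begin{equation}\label{barbound}
b(Z)\leq h(M,\mathcal T)\leq\sum_{w\leq\dim M}h\big(M,(\mathcal T_\bullet^w,\delta)\big);
\end{equation}
the calculation below shows that all these complexes have bounded cohomology.

The complex $(\mathcal T_\bullet,\delta)$ represents $\mathcal P\otimes_\Lambda^L\mathcal Q$, where $d$ now is forgotten and $\mathcal P$ and $\mathcal Q$ are just graded $\Lambda$-modules. Filter them by the submodules $\mathcal P^{\geq p}$ and $\mathcal Q^{\geq q}$. The successive quotients are $\mathcal P^p$ and $\mathcal Q^q$, on which $\Lambda$ acts through $\mathcal R:=\Lambda^0=g^{-1}\OO_W$. It suffices to show that the part of $\mathcal P^p\otimes_\Lambda^L\mathcal Q^q$ of form degree $p+q+a$ is, up to a shift, the complex in \eqref{sum}.

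Since $\Lambda$ is the exterior algebra of the locally free $\mathcal R$-module $\Lambda^1$, the $\Lambda$-module $\mathcal R$ has the Koszul resolution with terms $S^a\Lambda^1\otimes_{\mathcal R}\Lambda$, $a\geq0$, where $S^a\Lambda^1$ has form degree $a$. This resolution is locally split over $\mathcal R$. Hence, $\mathcal P^p$ has a resolution with terms
$$
\mathcal G_a=\mathcal P^p\otimes_{\mathcal R}S^a\Lambda^1\otimes_{\mathcal R}\Lambda.
$$
Since $\Lambda$ is flat over $\mathcal R$,
$$
\mathcal G_a\otimes_\Lambda^L\mathcal Q^q
=(\mathcal P^p\otimes_{\mathcal R}S^a\Lambda^1)\otimes_{\mathcal R}^L\mathcal Q^q
=\Omega_M^p\otimes g^*S^a\Omega_W^1\otimes Lg^*\Omega_B^q.
$$
This complex is concentrated in form degree $p+q+a$. In that degree, therefore, $\mathcal G_a$ is the only term of the resolution that contributes. The proposition now follows from \eqref{barbound}.
\end{proof}

\section{Small eigenvalues on a graph}\label{graph}

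In this section $X$ and $Y$ are as in Theorem~\ref{thm1} and $\omega$ is the product metric on $W=X\times Y$. We let $f\colon X\to Y$ be a holomorphic mapping, $i\colon X\to W$ its graph embedding, and
$$
L=\log(e+\|df\|).
$$
Let $D_f$ be the operator $\debar+\debar^*$ on $(m,\bullet)$-forms in $X$ with respect to the metric $i^*\omega$. Thus $D_f=D_G$, where $G$ is the canonical bundle $K_X$ with the metric induced by $i^*\omega$. Constants denoted by $C$ are independent of $f$.

\begin{proposition}\label{weyl}
For each $\lambda>0$ there is a constant $C$ such that
$$
\N(D_f,\lambda)\leq C\vol(\Gamma_f)\,L^{2m+1}.
$$
\end{proposition}

The proof is a quantitative form of the finiteness argument of Cartan and Serre \cite{CS}. It uses two estimates that hold regardless of the curvature of $\Gamma_f$: H\"ormander's estimate for $(m,q)$-forms, and a heat kernel bound for minimal submanifolds.

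We replace $\omega$ by $\rho^{-2}\omega$, where $\rho>0$ is small and will be chosen independently of $f$. This multiplies $D_f^2$ by $\rho^2$. Until the end of the proof of Proposition~\ref{weyl}, norms of forms refer to the rescaled metric, while $\vol(\Gamma_f)$ and $\|df\|$ keep their original meaning.

There is a constant $c_0$, depending only on $\dim W$, such that for all small $\rho$ there are finitely many holomorphic charts
$$
z_\nu=(z_\nu',z_\nu'')\colon U_\nu\xrightarrow{\ \sim\ }\{|z|<3\},\qquad U_\nu\subset W,
$$
with the following properties:
\begin{itemize}
\item[(a)] $z_\nu'$ and $z_\nu''$ are local coordinates in $X$ and $Y$, respectively, and the Euclidean K\"ahler form $\beta_\nu$ of the chart satisfies $\beta_\nu/2\leq\rho^{-2}\omega\leq2\beta_\nu$.
\item[(b)] Each $U_\nu$ intersects at most $c_0$ of the charts.
\item[(c)] There is a partition of unity $\{\chi_\nu\}$ on $W$ with $\operatorname{supp}\chi_\nu\subset\{|z_\nu|<1\}$ and $|d\chi_\nu|\leq c_0$.
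\end{itemize}
Indeed, take as centers a maximal $1/10$-separated set. At each center, make an affine change of the coordinates of a fixed finite product atlas so that the rescaled metric is Euclidean there.

For a tuple $I=(\nu_0,\ldots,\nu_p)$ we let
$$
X_I=i^{-1}\Big(\bigcap_{\nu\in I}U_\nu\Big),\qquad X_I'=i^{-1}\Big(\bigcap_{\nu\in I}\{|z_\nu|<1\}\Big).
$$
Let $\mathcal C^{p,q}$ be the orthogonal sum, over all such $I$, of the spaces of square integrable $(m,q)$-forms in $X_I$. For a cochain $v=(v_I)$ we let $\|v\|'$ be the norm obtained by integrating only over the sets $X_I'$. We say that $v\in\mathcal C^{p,0}$ is holomorphic if all $v_I$ are.

\begin{lemma}\label{homotopy}
There are linear operators $Q$ and $R$ on the smooth $(m,\bullet)$-forms in $X$, and a linear operator $\kappa$ from cochains to forms in $X$, such that $Ru$ is a holomorphic cochain in $\bigoplus_{p\leq m}\mathcal C^{p,0}$,
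\begin{equation}\label{formula}
u=\debar Qu+Q\debar u+\kappa Ru,
\end{equation}
and
\begin{equation}\label{bounds}
\|Qu\|\leq c\|u\|,\qquad\|Ru\|\leq c\|u\|,\qquad\|\kappa Ru\|\leq c\|Ru\|'.
\end{equation}
The constant $c$ depends only on $\dim W$.
\end{lemma}

\begin{proof}
In this proof, bounded means bounded by a constant depending only on $\dim W$. Each $X_I$ is Stein, being a closed submanifold of an intersection of coordinate balls. If $\nu\in I$, then $i^*\beta_\nu$ is a K\"ahler metric on $X_I$ with a bounded potential. H\"ormander's theorem \cite[Chapter~VIII, \S6]{D2} holds for $(m,q)$-forms with respect to any K\"ahler metric on a Stein manifold. Applying it with the weight $|z_\nu|^2$ and using (a), we see that each $\debar$-closed square integrable $(m,q)$-form $v$ in $X_I$, $q\geq1$, equals $\debar w$ for some $w$ with $\|w\|/\|v\|$ bounded.

Let $\Pi$ be the orthogonal projection on the kernel of $\debar$ in $X_I$. For $q\geq1$ let $Sv$ be the minimal solution of $\debar w=\Pi v$, and let $S=0$ for $q=0$. Then $S$ is bounded, and $S\debar v=v-\Pi v$ for $v$ in the maximal domain of $\debar$. On this domain thus
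\begin{equation}\label{local}
\debar S+S\debar=1-P,
\end{equation}
where $P$ is the Bergman projection if $q=0$, and $P=0$ otherwise.

We now work with cochains in the domain of $\debar$. Let $\delta$ be the \v Cech coboundary, and let $\mathbf d=\delta+(-1)^p\debar$ and $\mathbf S=(-1)^pS$ on $\mathcal C^{p,q}$. By \eqref{local},
$$
T:=1-\mathbf{dS}-\mathbf{Sd}=P-\delta\mathbf S-\mathbf S\delta.
$$
The operator $T$ commutes with $\mathbf d$. It maps $\mathcal C^{p,q}$ to $\mathcal C^{p+1,q-1}$ if $q\geq1$, and it equals $P$ on $\mathcal C^{p,0}$. Hence, $T^{m+1}$ takes values in the holomorphic cochains. By (b), $T$ is bounded in the degrees $p\leq m+1$, which are the only ones that occur below. Moreover,
\begin{equation}\label{telescope}
1-T^{m+1}=\mathbf d\,\mathbf S'+\mathbf S'\mathbf d,\qquad\text{where}\quad\mathbf S'=\mathbf S(1+T+\cdots+T^m).
\end{equation}

Let $\iota u\in\mathcal C^{0,\bullet}$ be the cochain of restrictions of $u$, so that $\mathbf d\iota=\iota\debar$. Writing $\chi_\nu$ for $\chi_\nu\circ i$, we let, cf.\ \cite[\S9]{BT},
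$$
\kappa v=\sum_{\nu_0,\ldots,\nu_p}\chi_{\nu_0}\,\debar\chi_{\nu_1}\wedge\cdots\wedge\debar\chi_{\nu_p}\wedge v_{\nu_0\ldots\nu_p},\qquad v\in\mathcal C^{p,q}.
$$
Since $\sum\chi_\nu=1$ and $\sum\debar\chi_\nu=0$, we have $\kappa\iota=1$ and $\kappa\mathbf d=\debar\kappa$. By (b) and (c), $\|\kappa v\|$ is at most a bounded multiple of $\|v\|'$. In view of \eqref{telescope}, the lemma follows with $Q=\kappa\mathbf S'\iota$ and $R=T^{m+1}\iota$.
\end{proof}

Next we show that restriction of holomorphic forms from $X_I$ to $X_I'$ is close to an operator of controlled rank. The iteration in the proof is in the spirit of the dimension estimates for harmonic functions in \cite{CM}. We need the following theorem of Cheng, Li, and Yau \cite{CLY}: If $\Omega$ is a smoothly bounded relatively compact domain in a minimal submanifold of Euclidean space of real dimension $2m$, then its Dirichlet heat kernel is at most $(4\pi t)^{-m}$ on the diagonal. Taking the trace at $t=1/\mu$, it follows that the number of Dirichlet eigenvalues in $[0,\mu]$ is at most
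\begin{equation}\label{cly}
e\,(\mu/4\pi)^m\,|\Omega|,
\end{equation}
where $|\Omega|$ is the Riemannian volume.

\begin{lemma}\label{decay}
Fix $\rho$ and $\epsilon>0$. For each $I$, the space of square integrable holomorphic $m$-forms in $X_I$ has a subspace of codimension at most $C\vol(\Gamma_f)L^{2m+1}$ on which
$$
\|v\|_{L^2(X_I')}\leq\epsilon\|v\|_{L^2(X_I)}.
$$
\end{lemma}

\begin{proof}
Fix $\nu\in I$ and equip $X_I$ with the metric $i^*\beta_\nu$, with volume form $dV$. Then $X_I$ is a complex, hence minimal, submanifold of Euclidean space, and holomorphic functions on $X_I$ are harmonic. Since $\Gamma_f$ is a graph, the components of $z_\nu'$ are coordinates on $X_I$. We can thus write $v=\phi\,dz_{\nu,1}'\wedge\cdots\wedge dz_{\nu,m}'$, where $\phi$ is holomorphic. By (a),
\begin{equation}\label{distortion}
C^{-1}(1+\|df\|^2)^{-m}|\phi|^2\leq|v|^2\leq C|\phi|^2.
\end{equation}

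By (a), the function $\tau=\max_{\nu'\in I}|z_{\nu'}|$ on $X_I$ is locally Lipschitz with $|d\tau|\leq C$. Let $k\geq1$ be an integer and let
$$
\Omega_j=\{\tau<1+j/k\},\qquad j=0,\ldots,k.
$$
Then $\Omega_0=X_I'$, and the closure of $\Omega_k$ is contained in a smoothly bounded open set $\Omega\Subset X_I$. Notice that $|\Omega|\leq C\vol(\Gamma_f)$. For $j=1,\ldots,k$, choose Lipschitz functions $\eta_j$ that are $1$ on $\Omega_{j-1}$, vanish outside $\Omega_j$, and satisfy $|d\eta_j|\leq C_1k$. Since $\phi$ is harmonic, an integration by parts gives
\begin{equation}\label{cacc}
\int|d(\eta_j\phi)|^2\,dV=\int|d\eta_j|^2|\phi|^2\,dV\leq C_1^2k^2\int_{\Omega_j}|\phi|^2\,dV.
\end{equation}

We now require that, for each $j$, the function $\eta_j\phi$ be orthogonal to all Dirichlet eigenfunctions of $\Omega$ with eigenvalue at most $4C_1^2k^2$. By \eqref{cly}, these are at most $Ck^{2m+1}\vol(\Gamma_f)$ linear conditions on $v$. If they hold, then by \eqref{cacc},
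$$
\int_{\Omega_{j-1}}|\phi|^2\,dV\leq\int|\eta_j\phi|^2\,dV\leq\frac14\int_{\Omega_j}|\phi|^2\,dV.
$$
Combining these $k$ inequalities with \eqref{distortion} we get
$$
\|v\|^2_{L^2(X_I')}\leq C\,4^{-k}(1+\|df\|^2)^m\,\|v\|^2_{L^2(X_I)}.
$$
The factor in the right-hand side is at most $\epsilon^2$ for some $k\leq CL$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{weyl}]
Let $\mathcal H$ be the sum of the eigenspaces counted by $\N(D_f,\lambda)$. In the rescaled metric,
$$
\|\debar u\|^2+\|\debar^*u\|^2\leq\rho^2\lambda\|u\|^2,\qquad u\in\mathcal H.
$$
Fix $\rho$ so small that $2c\rho\sqrt\lambda\leq1/2$, with $c$ as in Lemma~\ref{homotopy}. For $u\in\mathcal H$ we have, by \eqref{formula} and \eqref{bounds},
$$
\|u\|^2=(Qu,\debar^*u)+(Q\debar u,u)+(\kappa Ru,u)\leq\tfrac12\|u\|^2+c\|Ru\|'\,\|u\|.
$$
Thus $\|u\|\leq2c\|Ru\|'$.

Apply Lemma~\ref{decay} with $\epsilon=1/(4c^2)$, and let $\mathcal H'$ be the space of all $u\in\mathcal H$ such that every component of $Ru$ is in the subspace given by that lemma. The number of tuples $I$ with $p\leq m$ is independent of $f$, so $\mathcal H'$ has codimension at most $C\vol(\Gamma_f)L^{2m+1}$ in $\mathcal H$. If $u\in\mathcal H'$, then $\|u\|\leq2c\epsilon\|Ru\|\leq\|u\|/2$. Hence $\mathcal H'=0$.
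\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Apply Proposition~\ref{bettiprop} to $i\colon X\to W$, and let $\pi_1\colon W\to X$ be the projection. Each term of \eqref{sum} is equal to $h(X,K_X\otimes Li^*\F)$, where
$$
\F=\pi_1^*(K_X^{-1}\otimes\Omega_X^p)\otimes S^a\Omega_W^1\otimes\Omega_B^q,\qquad p+q+a\leq m.
$$
These finitely many coherent sheaves on $W$ are independent of $f$. Fix one of them and let $(H,\alpha)$ be given by Lemma~\ref{dirac}. Using the metric $i^*\omega$ on $X$, we get
$$
h(X,K_X\otimes Li^*\F)\leq\dim\ker(D_f+V).
$$
Since $i$ is an isometric embedding for this metric, the pointwise norm of $i^*\alpha$ is at most that of $\alpha$. Therefore $\|V\|^2\leq\lambda$ for some $\lambda$ independent of $f$, and so $\|D_fu\|^2\leq\lambda\|u\|^2$ on the kernel of $D_f+V$. By \eqref{minmax} and Proposition~\ref{weyl},
$$
h(X,K_X\otimes Li^*\F)\leq\dim H\cdot\N(D_f,\lambda)\leq C\vol(\Gamma_f)L^{2m+1}.
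$$
Summing over $p$, $q$, and $a$ gives \eqref{main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Apply Theorem~\ref{thm1} to $f^n$, with $B$ equal to the diagonal $\Delta$ or to $A\times A'$. Since $\|d(f^n)\|\leq\|df\|^n$ we get
$$
b(Z_n)+\ell(Z_n)\leq C_f\,n^{2m+1}\vol(\Gamma_{f^n}),
$$
where $C_f$ is independent of $n$. This gives the first inequality in \eqref{growth}. By Yomdin's theorem \cite{Yo}, the exponential growth rate of the volume of a compact submanifold under iteration of a $C^\infty$ self-mapping of a compact manifold is at most the topological entropy. The second inequality follows, since $\Gamma_{f^n}=(\mathrm{id}_X\times f)^n(\Delta)$ and $h_{\mathrm{top}}(\mathrm{id}_X\times f)=h_{\mathrm{top}}(f)$.
\end{proof}

\section{Systems of analytic conditions}\label{systems}

In this section $X$ is a compact complex Hermitian manifold of dimension $m$, and constants depend only on $X$ and $\mathcal B$. Embed $\Omega_X^1$ smoothly in a trivial Hermitian bundle $X\times H_0$, and give the tensor powers $G(t)=(\Omega_X^1)^{\otimes t}$ the induced metrics.

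\begin{lemma}\label{trace}
There is a constant $C$ such that $\Tr e^{-D_{G(t)}^2}\leq C^{t+1}$ for all integers $t\geq0$.
\end{lemma}

\begin{proof}
As in the proof of Lemma~\ref{dirac}, $D_{G(t)}$ is the restriction to an orthogonal summand of an operator $D_{G(0)}+V_1+\cdots+V_t$ on $\E^{0,\bullet}(X)\otimes H_0^{\otimes t}$, where $\|V_e\|\leq C$. By \eqref{minmax} and Weyl's law for the fixed operator $D_{G(0)}$,
$$
\N(D_{G(t)},\mu^2)\leq(\dim H_0)^t\,\N\big(D_{G(0)},(\mu+Ct)^2\big)\leq C^{t+1}(1+\mu+t)^{2m}.
$$
The lemma follows since the trace is at most $\sum_{k\geq0}e^{-k^2}\N(D_{G(t)},(k+1)^2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
We begin with two reductions. Let $b_c$ denote the total dimension of the cohomology with compact supports. If $Z''$ is closed in $Z'$, then $b_c(Z'\setminus Z'')\leq b_c(Z')+b_c(Z'')$. Thus an inequation can be removed at the price of considering two systems, one without it and one with the corresponding equation. Up to a factor $2^s$ we can therefore assume that all conditions are equations.

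Next, give each occurrence of a variable a variable of its own, and add equations saying that consecutive occurrences of the same old variable are equal. This adds the diagonal to $\mathcal B$, multiplies $n+s$ by at most a constant, and does not change the complex space $Z$. We can thus assume that each variable occurs in at most three equations, and at most once in each.

Write the equations as $g_e(x)\in B_e$, $e=1,\ldots,s$, where $g_e\colon X^n\to X^{r_e}$ are coordinate projections. We apply Proposition~\ref{bettiprop} with
$$
M=X^n,\qquad W=\prod_eX^{r_e},\qquad g=(g_1,\ldots,g_s),\qquad B=\prod_eB_e.
$$
The sheaf $\Omega_B^q$ is the direct sum of the external products of $\Omega_{B_e}^{q_e}$ with $\sum q_e=q$. Since the factors depend on separate variables in $W$, these products coincide with the derived ones. In the same way $\Omega_M^p$ and $S^a\Omega_W^1$ decompose according to the factors $X$ of $M$ and $W$. The sum \eqref{sum} then has one term for each tuple of $n+s+\sum r_e$ non-negative integers with sum at most $mn$. The number of such tuples is at most
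$$
2^{mn+n+s+\sum r_e}\leq C^{n+s}.
$$
Exterior and symmetric powers are direct summands of tensor powers. Hence, each term is bounded by a number of the form
\begin{equation}\label{term}
h\big(M,G\otimes Lg_1^*\Omega_{B_1}^{q_1}\otimes^L\cdots\otimes^LLg_s^*\Omega_{B_s}^{q_s}\big),\qquad G=G(t_1)\boxtimes\cdots\boxtimes G(t_n),
\end{equation}
where $\sum t_j\leq mn$. It remains to see that \eqref{term} is at most $C^{n+s}$.

We use Lemma~\ref{dirac} with the product metrics on $M$ and $G$. The non-zero sheaves $\Omega_{B_e}^{q_e}$ belong to a fixed finite list, so $\dim H_e\leq C$ and $\|V_e\|\leq C_0$ for some constant $C_0$. We have $D_G=D_1+\cdots+D_n$, where $D_j$ is $D_{G(t_j)}$ acting in the $j$th variable. The $D_j$ are formally self-adjoint and anticommute, so
\begin{equation}\label{squares}
D_G^2=D_1^2+\cdots+D_n^2.
\end{equation}
If $x_j$ does not occur in the $e$th equation, then $D_j$ and $V_e$ are odd operators acting on different factors of a graded tensor product. They too anticommute, and hence $\operatorname{Re}(D_ju,V_eu)=0$ for all smooth $u$.

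Assume now that $(D_G+\sum_eV_e)u=0$. Since each variable occurs in at most three equations, by the Cauchy--Schwarz inequality and \eqref{squares},
$$
\|D_Gu\|^2=-\sum_{j,e}\operatorname{Re}(D_ju,V_eu)\leq3C_0\|u\|\sum_j\|D_ju\|\leq3C_0\sqrt n\,\|u\|\,\|D_Gu\|.
$$
Thus $\|D_Gu\|^2\leq9C_0^2n\|u\|^2$. In view of \eqref{kernel}, \eqref{minmax}, \eqref{squares}, and Lemma~\ref{trace}, the number \eqref{term} is at most
$$
e^{9C_0^2n}\prod_{e=1}^s\dim H_e\prod_{j=1}^n\Tr e^{-D_{G(t_j)}^2}\leq e^{9C_0^2n}\,C^{s+n+mn}.
$$
This proves the theorem.
\end{proof}

\begin{example}\label{mero}
Let $f$ be a meromorphic self-mapping of $X$ with indeterminacy set $I$, and let $B\subset X\times X$ be an analytic subset. Let $Z_n$ be the set of all $x$ such that $x,f(x),\ldots,f^{n-1}(x)$ are outside $I$ and $(x,f^n(x))\in B$. Then $Z_n$ is homeomorphic to the subset of $X^{n+1}$ defined by the $2n+1$ conditions
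$$
(x_0,x_n)\in B,\qquad x_j\notin I,\quad(x_j,x_{j+1})\in\Gamma_f,\quad j=0,\ldots,n-1.
$$
By Theorem~\ref{thm3}, $b_c(Z_n)\leq C^n$ for some $C$ independent of $n$. Replacing $\Gamma_f$ by any analytic subset of $X\times X$, we get the same bound for spaces of orbits of correspondences. \qed
\end{example}

\section{Isolated points on good manifolds}\label{good}

Let $W$ be a compact complex Hermitian manifold and $\Psi$ a holomorphic section of a vector bundle $E\to W$ of rank $r$. Let $\J$ be the ideal sheaf generated by $\Psi$ and $B$ its zero set. Let $A\subset W$ be an analytic set of pure dimension $p$ and $x$ an isolated point of $A\cap B$. The Hilbert--Samuel multiplicity $e_x(A)$ of the ideal $J_x=\J\OO_{A,x}$ is defined by
\begin{equation}\label{samuel}
\dim_\C\OO_{A,x}/J_x^t=e_x(A)\,t^p/p!+o(t^p),\qquad t\to\infty.
\end{equation}
If $\J$ is the ideal sheaf of a submanifold of codimension $p$, then $e_x(A)$ is the usual intersection multiplicity.

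\begin{proposition}\label{isolated}
There is a constant $C$ such that, for any pure-dimensional analytic set $A\subset W$,
$$
\sum_{x\ \text{isolated in}\ A\cap B}e_x(A)\leq C\vol A.
$$
\end{proposition}

We will let $t\to\infty$ for a fixed $A$, so that the singularities of $A$ only affect terms of lower order. If $E$ were a sum of line bundles we could use the Koszul complex of the $t$th powers of the components of $\Psi$. In general we use the pure resolutions of Eisenbud, Fl{\o}ystad, and Weyman instead. For integers $t\geq0$ and $0\leq j\leq r$, define partitions
$$
\epsilon_j=(\underbrace{1,\ldots,1}_{j},0,\ldots,0),\qquad\mu_j=(r-1,r-2,\ldots,0)+\epsilon_j,\qquad\lambda_j=t\mu_j+\epsilon_j.
$$
Let $F$ be a vector space of dimension $r$ and let $S_\lambda F$ be its Schur powers. By \cite[Theorem~3.2]{EFW}, applied to the degree sequence $d_j=j(t+1)$, there is a $GL(F)$-equivariant free resolution of a $\operatorname{Sym}F$-module of finite length whose $j$th term is $S_{\lambda_j}F\otimes\operatorname{Sym}F$, and whose differentials have degree $t+1$. Since the module has finite length, the resolution becomes an exact complex of vector spaces when evaluated at any non-zero point of $F^*$.

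Taking for $F$ the fibers of $E^*$ and evaluating at $\Psi$, we get a complex of holomorphic vector bundles
$$
\K_t\colon\quad0\to S_{\lambda_r}E^*\to\cdots\to S_{\lambda_1}E^*\to S_{\lambda_0}E^*\to0
$$
in degrees $-r,\ldots,0$. It is pointwise exact outside $B$, and the entries of its differentials are in $\J^{t+1}$. By Weyl's dimension formula,
\begin{equation}\label{rank}
\operatorname{rank}S_{\lambda_0}E^*=(t+1)^k,\qquad\text{where}\quad k=r(r-1)/2.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{isolated}]
The case $p=0$ is trivial. Since multiplicities and volumes are additive, we can assume that $A$ is irreducible. Let $g\colon M\to W$ be a resolution of singularities of $A$ followed by the inclusion. We will estimate $\dim\HH^0(M,g^*\K_t)$ from below and from above.

The complex $g^*\K_t$ is exact outside $g^{-1}(B)$. If $x$ is isolated in $A\cap B$, then $g^{-1}(x)$ is open and closed in $g^{-1}(B)$. Hence, each such $x$ contributes to $\HH^0(M,g^*\K_t)$ a direct summand $H_x$, which is the hypercohomology over $g^{-1}(U)$ for any small neighborhood $U$ of $x$. A germ $\sigma$ at $x$ of a section of $S_{\lambda_0}E^*|_A$ defines a class in $H_x$. If this class vanishes, then $g^*\sigma$ is locally in the image of the last differential of $g^*\K_t$. Since $g$ is proper, it follows that $|\sigma|=O(|\Psi|^{t+1})$ on $A$ near $x$. The components of $\sigma$ thus belong to the integral closure $\overline{J_x^{t+1}}$; see \cite{LT}. By \eqref{rank} we get
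$$
\dim H_x\geq(t+1)^k\dim_\C\OO_{A,x}/\overline{J_x^{t+1}}.
$$
The completion of $\OO_{A,x}$ is reduced, so by Rees' theorem \cite{Re} there is a $t_0$ such that $\overline{J_x^{t+1}}\subset J_x^{t-t_0}$ for all large $t$. In view of \eqref{samuel} thus
\begin{equation}\label{lower}
\dim\HH^0(M,g^*\K_t)\geq\frac{t^{p+k}}{p!}\sum_xe_x(A)-o(t^{p+k}).
\end{equation}

For the upper bound, let $\pi\colon\widetilde W\to W$ be the bundle of complete flags of $E^*$; its fibers have dimension $k$. Let $\widetilde M=M\times_W\widetilde W$ and let $\tilde g\colon\widetilde M\to\widetilde W$ be the projection. There are line bundles $L_\lambda\to\widetilde W$, with $L_{\lambda+\mu}=L_\lambda\otimes L_\mu$, such that by the Borel--Weil--Bott theorem
$$
H^q(M,g^*S_\lambda E^*)=H^q(\widetilde M,\tilde g^*L_\lambda)
$$
for all partitions $\lambda$ with at most $r$ parts. Fix Chern forms $\theta_j$ of $L_{\mu_j}$ and a Hermitian metric $\Theta$ on $\widetilde W$ such that $\pm\theta_j\leq\Theta$ for all $j$. These choices are independent of $A$. By Demailly's holomorphic Morse inequalities \cite{D1}, applied to $\tilde g^*(L_{\mu_j}^t\otimes L_{\epsilon_j})$,
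$$
\dim H^j(M,g^*S_{\lambda_j}E^*)\leq\frac{t^{p+k}}{(p+k)!}\int_{\widetilde M}\big|\tilde g^*\theta_j^{p+k}\big|+o(t^{p+k}).
$$
The integral is at most
$$
\int_{\widetilde M}\tilde g^*\Theta^{p+k}=\int_A\pi_*\Theta^{p+k}\leq C\vol A,
$$
since $\pi_*\Theta^{p+k}$ is a fixed smooth $(p,p)$-form in $W$. Hence,
\begin{equation}\label{upper}
\dim\HH^0(M,g^*\K_t)\leq\sum_{j=0}^r\dim H^j(M,g^*S_{\lambda_j}E^*)\leq C\vol(A)\,t^{p+k}+o(t^{p+k}).
\end{equation}
The proposition follows from \eqref{lower} and \eqref{upper} by letting $t\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm4}]
Let $W=Y\times Y$ and let $\Psi$ generate the ideal sheaf of the diagonal. The intersection multiplicity of $A_1$ and $A_2$ at an isolated point $x$ is $e_{(x,x)}(A_1\times A_2)$, and $\vol(A_1\times A_2)\leq2^{\dim Y}\vol(A_1)\vol(A_2)$. The first statement thus follows from Proposition~\ref{isolated} with $A=A_1\times A_2$. The second one follows by taking $A=\Gamma_{f^n}$.
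\end{proof}

\begin{remark}\label{hopf}
The Hopf surface $Y=(\C^2\setminus\{0\})/(z\sim2z)$ is good, by the argument used for algebraic surfaces in \cite{PSP}. Let $G$ be a flat line bundle whose monodromy is not a power of $2$. Then $G$ and $K_Y\otimes G^{-1}$ have no non-trivial sections, so $H^*(Y,G)=0$ by Serre duality and Riemann--Roch. The line bundle $G\boxtimes(K_Y\otimes G^{-1})$ therefore has no cohomology, and its restriction to the diagonal is the determinant of the conormal bundle. Serre's construction then gives a section of a rank $2$ bundle generating the ideal sheaf of the diagonal. Since products of good manifolds are good, there are non-K\"ahler good manifolds in every dimension $\geq2$. \qed
\end{remark}

\section{The obstruction in positive dimension}\label{obstruction}

Proposition~\ref{isolated} applies to any smooth hypersurface in any compact complex manifold. The following example shows that even in this case there is no corresponding bound for the volume of a proper intersection of positive dimension. We normalize $d^c$ so that $dd^c\log|z|^2=[0]$ in $\C$.

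\begin{example}\label{counter}
Write points of $\PP^5$ as $[x:y]$, where $x,y\in\C^3$. Let $M$ be the quotient of the open set $\{x\neq0,\ y\neq0\}$ by the group generated by $[x:y]\mapsto[2x:y]$. Then $M$ is a compact complex manifold. Let
$$
\omega_x=dd^c\log|x|^2,\qquad\omega_y=dd^c\log|y|^2,\qquad u=\log(|x|^2/|y|^2).
$$
The form $\omega_M=\omega_x+\omega_y+du\wedge d^cu$ is a Hermitian metric on $M$. For an integer $N\geq3$, consider the embedding
$$
g\colon\PP^2\to M,\qquad g(z)=[(e^{-N/2}z_0,z_1,z_2):(z_0,z_1,z_2)].
$$
We use the same symbols for the pullbacks to $\PP^2$. There $\omega_x$ and $\omega_y$ are K\"ahler forms in the class of a line, $dd^cu=\omega_x-\omega_y$, and $-N\leq u\leq0$. By Stokes' theorem,
\begin{equation}\label{surface}
\int_{\PP^2}\omega_M^2=4-2\int_{\PP^2}u\,(\omega_x^2-\omega_y^2)\leq4+2N.
\end{equation}
In the same way, the line $l_\zeta=\{z_1=\zeta z_0\}$ has area
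\begin{equation}\label{line}
\int_{l_\zeta}\omega_M=2-\int_{l_\zeta}u\,(\omega_x-\omega_y)\leq2+\sup_{l_\zeta}|u|.
\end{equation}
This is always at most $2+N$. If $|\zeta|\geq1/2$, then $u\geq-\log5$ on $l_\zeta$, and the area is less than $4$.

On $l_0$ we have $u=\log(e^{-N}+e^\sigma)-\log(1+e^\sigma)$, where $\sigma=\log|z_2/z_0|^2$. Thus $u'(\sigma)\geq1/3$ for $1-N\leq\sigma\leq-1$, and so
\begin{equation}\label{long}
\int_{l_0}\omega_M\geq\int_{l_0}du\wedge d^cu=\int_{\mathbb R}u'(\sigma)^2\,d\sigma\geq\frac{N-2}{9}.
\end{equation}

Now let $W=M\times\PP^1$, where $\PP^1$ has the Fubini--Study form $\omega_{FS}$ of mass $1$, and let $D=M\times\{0\}$. Let $A_N\subset W$ be the closure of the set of points $(g(z),(z_1/z_0)^N)$. The fiber of $A_N$ over a generic $w\in\PP^1$ consists of the $N$ lines $l_\zeta$ with $\zeta^N=w$, so
$$
\vol A_N=\int_{\PP^2}\omega_M^2+2\int_{w\in\PP^1}\Big(\sum_{\zeta^N=w}\int_{l_\zeta}\omega_M\Big)\,\omega_{FS}.
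$$
The disc $|w|<2^{-N}$ has mass at most $4^{-N}$. By \eqref{surface} and \eqref{line} thus
$$
\vol A_N\leq4+2N+2\big(4N+4^{-N}N(2+N)\big)=O(N).
$$
On the other hand, $A_N$ intersects $D$ properly and $[D]\wedge[A_N]=N[g(l_0)\times\{0\}]$. By \eqref{long}, this current has mass at least $N(N-2)/9$. Hence, there is no constant $C$ such that $\vol(D\cdot A)\leq C\vol A$ for all surfaces $A\subset W$ that intersect $D$ properly. \qed
\end{example}

\end{document}
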